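\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\PP{{\mathbb P}}
\newtheorem{thr}{Theorem}[section]
\newtheorem{df}[thr]{Definition}
\newtheorem{lm}[thr]{Lemma}
\newtheorem{pr}[thr]{Proposition}

\begin{document}
\title[Nonisotopic symplectic surfaces in elliptic surfaces]{Nonisotopic symplectic surfaces in the classes of nonnegative square of elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} Let $\omega$ be a very general K\"ahler form on an elliptic surface $E(n)$, $n\geq2$. We show that a class $A$ with $A^2\geq0$ has a connected symplectic representative exactly when $\omega\cdot A>0$ and $K\cdot A\geq0$. In that case it has infinitely many which are topologically isotopic, while no two are related by a diffeomorphism of $E(n)$. This extends the results of Vidussi, Fintushel--Stern and Etg\"u--Park on tori to higher genus and positive self-intersection.

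\section{Introduction and statement of the result}

One would like to know which homology classes of a symplectic $4$-manifold contain infinitely many smooth isotopy classes of connected symplectic surfaces. Fintushel and Stern \cite{FS2} found the first such classes among the even multiples of the fiber class $F$ of an elliptic surface. All multiples $qF$ with $q\geq2$ were treated in \cite{EP1,FS3}. Vidussi \cite{V} reached the primitive class: for $n\geq3$ and $q\geq1$, the class $qF$ of $E(n)$ contains infinitely many inequivalent symplectic tori. Etg\"u and Park \cite{EP2,EP3} obtained tori in primitive classes of $E(2)$ and $E(1)$, for suitable symplectic forms.

Much less is known in higher genus. The examples of Smith \cite{Sm}, and those of Park, Poddar and Vidussi \cite{PPV} in simply connected manifolds, have square zero and are distinguished by fundamental groups. It is asked in \cite{PPV} whether the pairs can be homeomorphic without being diffeomorphic. Rim surgery \cite{FS1} gives such pairs, but loses the symplectic condition. Hayden \cite{Hay} found symplectic ones in $4$-manifolds with convex boundary.

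We answer this question in closed manifolds, treating all classes of nonnegative square of $E(n)$ with a single K\"ahler form. A surface {\it of type $E(n)$} is a relatively minimal elliptic surface over $\PP^1$ with Euler number $12n$ and no multiple fibers. It is simply connected, with canonical class $K=(n-2)F$. We identify homology and cohomology by Poincar\'e duality.

\begin{thr}\label{main}
Let $\omega$ be a K\"ahler form on a surface $X$ of type $E(n)$, $n\geq2$, and let $A\in H_2(X,\Z)$ satisfy
\[ A^2\geq0,\qquad \omega\cdot A>0,\qquad K\cdot A\geq0 .\]
Assume that
\begin{itemize}
\item[$(*)$] the $\omega$-areas of the integral classes orthogonal to $A$ and $K$ are dense in $\R$.
\end{itemize}
Then $A$ is represented by infinitely many connected $\omega$-symplectic surfaces which are all topologically isotopic, and no two of which are related by a diffeomorphism of $X$.
\end{thr}

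Condition $(*)$ holds for every $A$ as soon as the periods of $\omega$ span a $\Q$-vector space of dimension at least $4$. This excludes only countably many $3$-dimensional subspaces from the $10n$-dimensional K\"ahler cone. When $A^2\geq0$, the other two inequalities are necessary for a connected symplectic representative to exist, the last one by the adjunction inequality. So for these forms the theorem decides every class of nonnegative square. Taking $A=qF$ gives the statement of \cite{V}, now for $n\geq2$ and with topologically isotopic tori. The theorem fails for $n=1$, where symplectic spheres in the class of a line are unique up to isotopy.

Here is the plan. We take a Lagrangian torus that meets a symplectic surface in a circle, give it a small positive area, and braid the surface with itself along it. Braiding comes from \cite{FS2,ADK}, and its combination with such a perturbation from \cite{EP2}. As in \cite{V}, we distinguish the surfaces by showing that their fiber sums have an unbounded number of Seiberg--Witten basic classes. In place of gluing formulas and Alexander polynomials, we count holomorphic tori of small area, in the manner of \cite{IP}. This works in any genus. We then build a model for each class $A$, and move $\omega$ close to the model by Ratner's theorem, a device used for symplectic packings in \cite{EV}.

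The method needs classes of small positive area orthogonal to $A$, and we do not know whether $(*)$ can be removed. For a given $A$ the conclusion persists under small perturbations of $\omega$, so it also holds for many rational forms. The case where $[\omega]$ is proportional to $A$ is not covered.

\section{Construction of the family of surfaces}\label{twist}

In this section and the next, $(X,\omega)$ is any closed symplectic $4$-manifold with $b_1=0$, and $\Sigma\subset X$ is a connected symplectic surface with $\Sigma^2\geq0$. We write $S^1=\R/\Z$.

\begin{df}
A Lagrangian torus $L$ is {\rm adapted} to $\Sigma$ if $[L]\neq0$ in $H_2(X,\R)$, if $L\cap\Sigma$ is a nonseparating circle of $\Sigma$, and if $L$ has a neighborhood
\[ N=S^1_x\times V,\qquad V=S^1_\phi\times[-1,1]_u\times[-\delta,\delta]_v, \]
in which $\omega=dx\wedge dv+\beta$ with $\beta=\delta\,d\phi\wedge du$, $L=\{u=v=0\}$, and $\Sigma\cap N=S^1\times C$ with $C=\{\phi=u=0\}$.
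\end{df}

Let $L$ be adapted. Fix $0<s<\delta/4$ and put $\eta=dv+s\,d\phi$. Embed the disk $D=\{|z|\leq0.9\}\subset\C$ in $V$ by
\begin{equation}\label{disk}
z\mapsto(\phi,u,v)=(\operatorname{Re}z+\tfrac12,\ \operatorname{Im}z,\ -s\operatorname{Re}z).
\end{equation}
It is tangent to $\ker\eta$ and meets $C$ at $z=\pm\frac12$. For $k\geq1$ choose a nonincreasing smooth function $\alpha$, equal to $2\pi k$ on $[0,0.7]$ and to $0$ on $[0.8,0.9]$, with $\alpha'<-3$ wherever $1\leq\alpha\leq2\pi k-1$. Then
\[ \tau(z)=e^{i\alpha(|z|)}z \]
preserves area and is supported in the annulus $\mathcal A=\{0.7\leq|z|\leq0.8\}$, which misses $C$. Let $V_k$ be obtained by cutting $V$ along $D$ and gluing the point $z$ of the lower side to the point $\tau(z)$ of the upper side. The forms $\eta,\beta$, the field $\partial_v$ and the arc $C$ descend to $V_k$.

The flow of $\partial_v$ defines a collar $D\times[0,s/2]$ above $D$, with coordinates $(z,h)$ and $\eta=dh$. Let $\chi(h)$ decrease from $1$ to $0$ and be constant near the ends. The map $(z,h)\mapsto(e^{-i\chi(h)\alpha(|z|)}z,h)$ extends by the identity to a diffeomorphism $V_k\to V$. It carries $C$ to an arc $C_k$ with $k$ full twists between the two strands crossing the collar. Define
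\[ \Sigma_k=(\Sigma\setminus N)\cup(S^1\times C_k). \]
This connected surface is homologous to $\Sigma$, and its isotopy class does not depend on $s$.

\begin{lm}\label{basic}
{\rm (i)} Every $\Sigma_k$ is symplectic for any symplectic form which is positive on $\Sigma$ and equals $dx\wedge\eta+\beta$ on $N$.

{\rm (ii)} If a meridian of $L$ is nullhomotopic in $X\setminus(\Sigma\cup L)$, then $\pi_1(X\setminus\Sigma_k)$ is a quotient of $\pi_1(X\setminus\Sigma)$.
\end{lm}

\noindent{\bf Proof:} Part (i) holds because $\eta$ is positive on $C_k$.

For (ii), extend (\ref{disk}) to the square $|\operatorname{Re}z|,|\operatorname{Im}z|\leq1$, and join its two edges in $\{\phi=\frac12\}$ to the top and bottom of $V$ by vertical rectangles. This gives a meridian disk of $V$ meeting $C$ only at $z=\pm\frac12$. Twisting $V$ along it $k$ times takes $C$ to $C_k$, up to isotopy. Hence $\pi_1(\partial V\setminus C_k)\to\pi_1(V\setminus C_k)$ is onto, as it is for $C$. By van Kampen's theorem, $\pi_1(X\setminus\Sigma_k)$ is a quotient of $\pi_1(X\setminus(\Sigma\cup N))=\pi_1(X\setminus(\Sigma\cup L))$. Since $L\setminus\Sigma$ is connected and has trivial meridian, the last group is $\pi_1(X\setminus\Sigma)$. \qed

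\section{Fiber sums associated to $\Sigma_k$}

A {\it cable} of a surface is a connected embedded surface in a tubular neighborhood on which the projection is an unbranched covering. A surface is a cable of itself, and this is the main case. A cable of a symplectic surface becomes symplectic when shrunk towards the zero section.

Let $\Sigma_k^*$ be a cable of $\Sigma_k$, of genus $g$. A smooth curve of bidegree $(2,g+1)$ in $\PP^1\times\PP^1$ has genus $g$ and square $4g+4$. Blowing up points on it gives a pair $(Z,\Sigma')$ with $(\Sigma')^2=-(\Sigma_k^*)^2$. A {\it fiber sum} of $(X,\Sigma_k^*)$ and $(Z,\Sigma')$ is formed using any orientation-preserving diffeomorphism of the surfaces, and any orientation-reversing isomorphism of normal bundles over it. The result may depend on these choices, so we prove a bound valid for all of them.

We use Taubes' theorem \cite{Ta}. On a closed symplectic $4$-manifold with $b^+>1$, the Seiberg--Witten invariant of the canonical spin$^c$ structure twisted by a class $E$ is $\pm Gr(E)$. When $E^2=K\cdot E$, the number $Gr(E)$ is a weighted count, for a generic compatible almost complex structure, of disjoint unions of embedded holomorphic curves with multiplicities and total class $E$. A single curve of multiplicity one has weight $\pm1$.

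\begin{pr}\label{count}
Every fiber sum $M_k$ of $(X,\Sigma_k^*)$ and $(Z,\Sigma')$ has $b^+>1$ and at least $2k$ basic classes.
\end{pr}

\noindent{\bf Proof:} {\it The symplectic form.} Let $P$ be the $(\phi,u)$-annulus minus the open disk of radius $0.1$ about the origin. Put $Y=P\times[-\delta,\delta]$, and let $Y_k\subset V_k$ be the result of regluing $Y$ along $\mathcal A$. Under $V_k\cong V$, the surface $\Sigma^*_k$ corresponds to a cable $\Sigma^*$ of $\Sigma$, which we shrink until it is symplectic and misses $S^1\times Y$. Thus $M_k$ is obtained from a fiber sum $M$ of $(X,\Sigma^*)$ and $(Z,\Sigma')$ by replacing $S^1\times Y$ with $S^1\times Y_k$. Changing $s$ moves $\mathcal A$ by an isotopy in $Y$, so we may take $s$ as small as we like. After scaling the form of $Z$, Gompf's theorem \cite{G} gives a symplectic form $\omega_M$ on $M$ equal to $\omega$ on $S^1\times Y$.

Let $\lambda=\{u=1\}$ and let $\mu$ be the boundary of the removed disk, both placed in the top face of $Y$. The tori $S^1\times\lambda$ and $R=S^1\times\mu$ form a basis of $H_2(S^1\times Y)$. We claim they are independent in $H_2(M,\R)$.

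The torus $R$ is homologous to the union of the rim tori over the preimage of $L\cap\Sigma$ in $\Sigma^*$. This preimage has nonzero intersection number with some curve in $\Sigma^*$. A lift of that curve to the normal circle bundle bounds rationally on both sides, since $X\setminus\Sigma^*$ and $Z\setminus\Sigma'$ have $b_1=0$. We obtain a class pairing nontrivially with $R$. Next, $[L]$ and $[\Sigma]$ are independent, because $\omega\cdot L=0<\omega\cdot\Sigma$. So some surface disjoint from a tubular neighborhood of $\Sigma$ pairs nontrivially with $S^1\times\lambda$ and trivially with $R$. This proves the claim. The same argument gives $[R]\neq0$ in $H_2(M_k,\R)$.

By the claim, $dx\wedge d\phi$ extends from $S^1\times Y$ to a closed form $\Omega$ on $M$. For small $s$, the form $\omega_M+s\Omega$ is symplectic and equals $dx\wedge\eta+\beta$ on $S^1\times Y$. It therefore descends to $M_k$. There $R$ is a nonzero class of square zero and area zero, so $b^+(M_k)>1$.

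{\it Curves of small area.} Choose a compatible $J$ on $M_k$ which, on $S^1\times Y_k$, is $x$-invariant, sends $\partial_x$ to $\partial_v$, and preserves $\ker dx\cap\ker\eta$. Outside a fixed compact subset of the interior of $S^1\times Y$, choose it to converge smoothly as $s\to0$. By the monotonicity lemma there is $\epsilon_0>0$, independent of $s$, such that a connected nonconstant closed $J$-curve not contained in $S^1\times Y_k$ has area at least $\epsilon_0$. The same holds for sufficiently small perturbations of $J$. Fix $s<\epsilon_0$.

On the solid torus $V_k$, the form $\beta$ is exact and $\eta$ has periods $s\Z$. Hence closed curves in $S^1\times Y_k$ have area in $s\Z$. Moreover $\beta$ is nonnegative on $J$-complex lines, and vanishes only on the line spanned by $\partial_x,\partial_v$. By Stokes' theorem, the $J$-curves of area at most $s$ are exactly the tori $S^1\times\gamma$, where $\gamma$ is a closed orbit of $\partial_v$ of period $s$.

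{\it The orbits.} A closed orbit must cross $D$. By (\ref{disk}), return times to $D$ are at least $s$, and the flow takes $z$ to $z-1$ in time $s$. So the orbits of period $s$ correspond to the solutions of
\[ \tau(z)=z+1 .\]
These lie in $\mathcal A$ and satisfy $|z|=|z+1|$, that is, $\operatorname{Re}z=-\frac12$. Put $t=|z|$ and $\psi(t)=2\arcsin(1/2t)$. Comparing arguments gives
\begin{equation}\label{orbits}
\begin{array}{lll}
\alpha(t)=2\pi j-\psi(t), & 1\leq j\leq k, & \text{if }\operatorname{Im}z>0,\\
\alpha(t)=2\pi j+\psi(t), & 0\leq j\leq k-1, & \text{if }\operatorname{Im}z<0.
\end{array}
\end{equation}
On $[0.7,0.8]$ we have $1<\psi<2$ and $|\psi'|<3$. By the choice of $\alpha$, each of these equations has exactly one solution, and it is simple. Since $|z|=|z+1|$ also cuts out its line transversally, there are $2k$ orbits, all nondegenerate.

To find their homology classes, slide the point where an orbit crosses $\mathcal A$ radially outwards and off $\mathcal A$. The resulting loop in $Y\setminus\mathcal A$ does not cross the disk $|z|\leq0.8$. Its class is therefore the combination of $\lambda$ and $\mu$ given by its projection to $P$. That projection is homotopic to the projection of the circular arc of angle $\alpha(t)$ from $z$ to $z+1$. The upper arc of angle $-\psi$ gives $\lambda$, the lower arc of angle $\psi$ gives $\lambda+\mu$, and a full turn gives $2\mu$. By (\ref{orbits}), there is exactly one torus in each of the distinct classes
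\[ E_i=[S^1\times\lambda]+i[R],\qquad 1\leq i\leq2k .\]

{\it The count.} The normal Cauchy--Riemann operator of $S^1\times\gamma$ has the form $\partial_x+\mathcal L$. Here $\mathcal L$ is the self-adjoint operator on $\gamma$ whose kernel consists of the periodic solutions of the linearized flow. Since
\[ \|(\partial_x+\mathcal L)\xi\|^2=\|\partial_x\xi\|^2+\|\mathcal L\xi\|^2 \]
and $\gamma$ is nondegenerate, this index zero operator is invertible.

Now perturb $J$ to a generic structure. No curve has area less than $s$, so only connected curves of multiplicity one contribute to $Gr(E_i)$. They are tori by adjunction, and they cannot bubble. Gromov compactness and the implicit function theorem show that, for a small perturbation, there is exactly one. So $Gr(E_i)=\pm1$, and Taubes' theorem gives $2k$ basic classes. \qed

\begin{thr}\label{finite}
For each $k\geq1$ let $\Sigma_k^*$ be a cable of $\Sigma_k$. Then each diffeomorphism type of pairs occurs only finitely often among the $(X,\Sigma_k^*)$.
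\end{thr}

\noindent{\bf Proof:} Fix $j$ and a fiber sum $M_j$. Suppose $(X,\Sigma^*_k)\cong(X,\Sigma^*_j)$, preserving both orientations. Then $M_j$ is also a fiber sum for $\Sigma_k^*$. So $2k$ is at most the number of basic classes of $M_j$, which is finite. Forgetting the two orientations merges at most four oriented types. \qed

\section{A model for each homology class}

We now construct surfaces in $E(n)$ with adapted tori. We begin with a way of taking multiples of a surface of negative square.

\begin{lm}\label{mult}
Let $B,T$ be connected symplectic surfaces in a symplectic $4$-manifold $X$, meeting transversally and positively in $\ell$ points. Suppose $B^2=-\nu$, where either $\nu=2$, or $\nu=1$ and $B$ has positive genus. If $d\geq1$ and $2\ell\geq d\nu$, then $d[B]+[T]$ is represented by a connected symplectic surface $\Sigma$ which agrees with $T$ outside an arbitrarily small neighborhood of $B$. Moreover $\pi_1(X\setminus\Sigma)$ is a quotient of $\pi_1(X\setminus(B\cup T))$.
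\end{lm}

\noindent{\bf Proof:} Identify a tubular neighborhood $U$ of $B$ with a disk bundle in a complex line bundle $\mathcal N$. After a small isotopy, $T\cap U$ consists of $\ell$ fibers. Near each of them we have base and fiber coordinates $(z,w)$ in which the symplectic form is standard.

Consider smooth unbranched multisections of $\mathcal N$ with finitely many {\it poles}, at each of which one sheet has the form $w=1/z$. A bundle automorphism covering a diffeomorphism of $B$ moves up to $\ell$ poles to points of $B\cap T$, matching the coordinates. After multiplication by a small $\epsilon$ the multisection is symplectic, and each sheet $zw=\epsilon$ can be joined symplectically to $T$ near $\partial U$. We will find a multisection of degree $d$ with $\lceil d\nu/2\rceil$ poles, at least one on each component, whose only singularities are positive transverse double points. Adding the unused fibers of $T$ and resolving all double points then gives $\Sigma$.

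If $\nu=2$, let $G$ be the graph of a section with one pole. If $\nu=1$, choose a section $\zeta$ with one pole $p$ and no zeros. Take the graphs of $0$ and $\zeta$, and over a nonseparating annulus replace them by $\frac12(1\pm e^{\pi i\chi})\zeta$, where $\chi$ goes from $0$ to $1$ across the annulus. This is a connected multisection $G$ of degree $2$.

In both cases $G$ is a section with one pole of a bundle of degree $-2$, over $B$ or a double cover. That bundle has a nowhere zero section $\xi$ with one double pole, equal to $z^{-2}$ near the pole of $G$. For small $t\in\C$, add $t\xi$ to $G$ and modify the result near the pole to $1/(z-t)$. This gives disjoint parallel copies $G_t$. We take $d$ of them if $\nu=2$, and $\lfloor d/2\rfloor$ if $\nu=1$.

If $\nu=1$ and $d$ is odd, one more sheet is needed. Let $\rho:B\to\C\cup\{\infty\}$ map an open disk about $p$, missing the annulus, by an orientation-preserving diffeomorphism onto the complement of $2$. Let it equal $2$ elsewhere, and equal $z$ near $p$. The graph $G'$ of $\rho\zeta$ has one pole. It meets $G$ once, positively, over $\rho^{-1}(1)$. Adding $G'$ completes the multisection.

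For the last assertion it suffices to show that $\pi_1(U\setminus\Sigma)$ is generated by loops in $\partial U$. Resolving double points preserves this property, so we work before resolving. Suppose first that there is at most one copy of $G$. Away from finitely many fibers, the complement is a bundle of punctured disks. Its group is generated by loops in $\partial U$ and loops in one fiber. Moving that fiber towards a pole pushes a meridian of the escaping sheet into $\partial U$. With at most two sheets, this meridian and the boundary circle generate the group of the fiber. For $G\cup G'$, use the arc $\rho^{-1}[-\infty,0]$. Over it the sheets $\rho\zeta,0,\zeta$ are collinear, and the two outer ones escape at its two ends, so the same conclusion holds. Finally, replacing $G$ by parallel copies adds as generators only loops in one normal disk of $G$, and this disk can be taken in $\partial U$. \qed

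\begin{pr}\label{model}
Let $X$ be of type $E(n)$, $n\geq2$, and let $A$ be an integral class with $A^2\geq0$ and $A\cdot F\geq0$. Let $v,p$ be positive numbers, with $p=m$ if $A=mF$. There are a K\"ahler surface $(X_0,\omega_0)$ of type $E(n)$, a connected symplectic surface $\Sigma\subset X_0$ and an adapted torus $L$ such that:
\begin{itemize}
\item[(a)] some isometry $H_2(X,\Z)\to H_2(X_0,\Z)$ takes $F$ to $F$ and $A$ to $[\Sigma]$;
\item[(b)] $\omega_0\cdot F=1$, $\omega_0\cdot\Sigma=p$ and $[\omega_0]^2=v$;
\item[(c)] $\pi_1(X_0\setminus\Sigma)$ is cyclic, and a meridian of $L$ is nullhomotopic in $X_0\setminus(\Sigma\cup L)$;
\item[(d)] $[\omega_0]$ and $[L]$ are linearly independent modulo the span of $F$ and $[\Sigma]$.
\end{itemize}
\end{pr}

\noindent{\bf Proof:} Assume $A\notin\Z F$, and write $A=dB'+mF$ with $d\geq1$ and $B'$ primitive modulo $F$. Put $q=B'\cdot F\geq0$. (If $A=mF$, the construction below applies with $d=j=b_1=b_2=\lambda=0$, with $B$ omitted and $\Sigma=T$.)

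{\it The K\"ahler surface.} Let $\mathcal C\to\PP^1$ be a double cover with $2n$ branch points and involution $\iota$. Let $X_0$ be the minimal resolution of $(\mathcal C\times T^2_{x,y})/(\iota,-1)$. It has $2n$ fibers of type $I_0^*$ and is of type $E(n)$.

The preimage of a disk containing three branch points is a one-holed torus $\mathcal C_1\subset\mathcal C$. Choose a smooth map $(r_1,\theta_1):\mathcal C\to T^2$ intertwining $\iota$ and $-1$. We require it to send the interior of $\mathcal C_1$ by an orientation-preserving diffeomorphism onto the complement of $(\frac12,\frac12)$, and to be constant elsewhere. If $n\geq3$, define $\mathcal C_2$ and $(r_2,\theta_2)$ in the same way from a disjoint disk. If $n=2$, omit all terms with index $2$.

For an invariant area form $\sigma$ on $\mathcal C$, real numbers $\lambda,b_1,b_2$, and $c>0$, set
\[ \hat\omega=(dx+\lambda\,dr_1)\wedge(dy-b_1d\theta_1-b_2d\theta_2)+\sigma+c\,dr_1\wedge d\theta_1 .\]
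Take $(x+\lambda r_1)+i(y-b_1\theta_1-b_2\theta_2)$ as a local holomorphic coordinate along the fibers. It is defined up to additive constants. For this complex structure the involution is holomorphic and $\hat\omega$ is K\"ahler. For small $\epsilon>0$, the resolution carries a K\"ahler form $\omega_0$ which gives area $\epsilon$ to the $8n$ exceptional spheres, and agrees with $\hat\omega$ outside prescribed neighborhoods of them. We have $\omega_0\cdot F=1$ and
\begin{equation}\label{vol}
[\omega_0]^2=c+\textstyle\int\sigma-4n\epsilon^2 .
\end{equation}
The {\it necks} $\{\frac18\leq r_i\leq\frac38\}\times T^2$ embed in $X_0$. Let $f_i$ be a torus in the $i$-th neck with $r_i,y$ constant, oriented by $(\partial_x,-\partial_{\theta_i})$. Its area is $b_i$. We take $b_2>0$, so $f_2$ is symplectic.

{\it The surface $B$.} Let $\theta=\theta_1+\theta_2$ if $q$ is odd and $n\geq3$, and $\theta=\theta_1$ otherwise. Then
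\[ \hat B=\{x=0,\ qy=\theta\} \]
is a connected invariant surface of square zero. It is a $q$-fold cover of $\mathcal C$ if $q>0$, and a torus with coordinates $(r_1,y)$ if $q=0$. On it
\[ \hat\omega=\sigma+\kappa\,dr_1\wedge dy,\qquad \kappa=cq+\lambda(1-qb_1).\]
We will have $qb_1\neq1$, so $\lambda$ can be chosen to give $\kappa$ any positive value. Then $\hat B$ is symplectic.

Before resolving, make $\hat B$ holomorphic near the fixed points by a local equivariant isotopy through symplectic surfaces. It contains $4$ fixed points if $q$ is even, and $2n$ if $q$ is odd. So the proper transform of its quotient is a symplectic surface of square $-2$ or $-n$ respectively. For odd $q$, add $\lceil n/2\rceil-1$ parallel copies of $f_2$, each meeting it once positively, and resolve the intersections. In all cases we obtain a connected symplectic surface $B$ with
\[ B\cdot F=q,\qquad B\cdot f_1=1,\qquad B^2=-\nu, \]
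where $\nu=2$, or $\nu=1$ and $B$ has positive genus.

Since $K$ is characteristic, $B'^2=B^2+2j$ for an integer $j$. We may assume $j\neq0$. Indeed, if $j=0$ then $A^2\geq0$ forces $q>0$, and we replace $(B',m)$ by $(B'-F,m+d)$. The class $B+jf_1$ is primitive modulo $F$, as it pairs to $1$ with $f_1$. By Lemma \ref{normal} there is an isometry taking $F$ to $F$ and $B'$ to $B+jf_1$. It takes $A$ to $dB+mF+djf_1$. Put $\ell=qm+dj$. Since $A^2=2d\ell-\nu d^2$, we have $2\ell\geq d\nu$.

{\it The surface $\Sigma$.} Choose $b_1$ with $qb_1\neq1$ so that $m+djb_1$ is positive and small. In the $(r_1,\theta_1,y)$-factor of the first neck, choose an embedded loop $\gamma$ on which $r_1$ is a Morse function with two critical points. We take its $(y,\theta_1)$-projection to be a generic $C^1$-small perturbation of a linear loop with velocity $(m,-dj)$. The torus $T=S^1_x\times\gamma$ has class $mF+djf_1$. It is symplectic because $dy-b_1d\theta_1>0$ on $\gamma$. It meets $B$ positively in $\ell$ points because $q\,dy-d\theta_1>0$ on $\gamma$. Lemma \ref{mult} now gives $\Sigma$, and (a) holds.

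The area of $\Sigma$ is $d\kappa/2$ plus a term independent of $c$ and $\kappa$. That term tends to zero with $\int\sigma$, $b_2$, $m+djb_1$ and $\epsilon$. Fix these four quantities small, choosing $\epsilon$ last and uniformly for $(c,\kappa)$ in a compact neighborhood of $(v,2p/d)$. By (\ref{vol}), a choice of $(c,\kappa)$ in this neighborhood gives (b).

The complement of the first neck consists of the complements of a regular fiber in $E(1)$ and in $E(n-1)$. Both are simply connected \cite{GS}. Since $r_1|_\gamma$ has one minimum, the group of the neck minus $T$ is generated by one boundary component and one meridian. So $\pi_1(X_0\setminus T)$ is cyclic. Removing $B$ does not change this group, because an exceptional sphere meets $B$ once and misses $T$. By Lemma \ref{mult}, $\pi_1(X_0\setminus\Sigma)$ is cyclic.

{\it The torus $L$.} Let $(r_0,\theta_0,y_0)$ be a generic point of $\gamma$, and put $L=\{\theta_1=\theta_0,\ y=y_0\}$. This Lagrangian torus, with coordinates $(x,r_1)$, embeds in $X_0$ and misses $B$. It meets $T$ in one $x$-circle. Taking the neighborhood in Lemma \ref{mult} small, this circle is $L\cap\Sigma$. It does not separate $\Sigma$, since it meets the loop $\{\frac12\}\times\gamma$ once.

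Near $L$ write $\sigma+c\,dr_1\wedge d\theta_1=dr_1\wedge d\Theta$, where $\Theta(r_1,\theta_1)$ vanishes for $\theta_1=\theta_0$. With $y'=y-y_0-b_1(\theta_1-\theta_0)$ we get
\[ \omega_0=dx\wedge dy'+dr_1\wedge d(\Theta+\lambda y').\]
Near the chosen point $\gamma$ is a graph over the $y'$-axis. Cutting off this graph, we may assume that $r_1=r_0$ and $\Theta+\lambda y'=0$ along $\gamma$ there. This keeps $\Sigma$ symplectic and, after rescaling one coordinate, gives the required neighborhood $N$.

The quotient of the torus $\{x=\frac12,\ r_1=0\}$ is a sphere through four singular points. The resolution of each singular point has a simply connected neighborhood, so we obtain a map of a sphere $Q$ into $X_0$. It meets $L$ transversally once, and misses $\Sigma$ and a fiber. Hence $[L]\neq0$, so $L$ is adapted, and (c) holds. An exceptional sphere over $x=\frac12$ has positive area and misses $\Sigma$, $L$ and a fiber. Pairing with it and with $Q$ proves (d). \qed

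\section{K\"ahler forms with the same periods}\label{kahler}

On a surface of type $E(n)$, a K\"ahler class and $H^{2,0}$ determine an orientation of the maximal positive subspaces of $H^2(X,\R)$. Call an isometry between the lattices of two such surfaces {\it admissible} if it preserves this orientation and the class $K$.

We use two standard facts. First, on a compact surface with $b_1=0$, a real $(1,1)$-class is K\"ahler if it lies in the positive cone and is positive on all curves \cite{Bu,La}. In particular, a $(1,1)$-class containing a form that tames the complex structure is K\"ahler. Second, if a fixed class contains a taming form at each point of a path of complex structures, then all these forms are isotopic. This follows from Moser's theorem, since taming is an open and convex condition.

We also recall Kodaira's twisting construction; see \cite[Ch.~I]{FM}. Choose an affine coordinate $z$ on the base with a smooth fiber over $0$. The holomorphic $2$-forms have a basis $\Omega_j=z^j\Omega_0$, $0\leq j\leq n-2$. Near that fiber, define a vertical holomorphic vector field $\xi$ by $\iota_\xi\Omega_0=dz$. For $t\in\C^{n-1}$, reglue a neighborhood of the fiber to the complement of the fiber by the time-one flow of $\sum t_jz^{-j-1}\xi$. This gives a holomorphic family $X^t$ of surfaces of type $E(n)$, with $(X^t)^{t'}=X^{t+t'}$. The forms $\Omega_j$ descend to $X^t$. Integrating over the cylinder swept out by the flow, and taking residues, gives
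\begin{equation}\label{period}
[\Omega_j^t]=[\Omega_j]\pm2\pi i\,t_jF .
\end{equation}
So a real class $a$ with $a\cdot F\neq0$ has type $(1,1)$ on exactly one $X^t$, and $t$ depends continuously on $a$ and $X$.

\begin{pr}\label{unique}
Let $(X,\omega)$ and $(X',\omega')$ be K\"ahler surfaces of type $E(n)$, $n\geq2$. Suppose the $\omega$-areas of the integral classes orthogonal to $K$ are dense in $\R$. Then every admissible isometry $g$ with $g[\omega]=[\omega']$ is induced by a symplectomorphism.
\end{pr}

\noindent{\bf Proof:} For $n=2$ this is known. Admissible isometries are induced by diffeomorphisms \cite{M}. Cohomologous forms that are K\"ahler for some complex structures differ by a homologically trivial diffeomorphism (\cite[Prop.~2.1]{To}; see also \cite{LN}). So let $n\geq3$, and put $a=[\omega]$. Then $gF=F$.

Let $W$ be the set of pairs $w=(g_2,g_3)$ of polynomials, of degrees at most $4n$ and $6n$, for which the Weierstrass surface $Y_w:y^2=x^3+g_2(z)x+g_3(z)$ over $\PP^1$ and its fiber over $0$ are smooth. It is Zariski open, hence connected.

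Choose an integral class $S$ on $X$ with $S\cdot F=1$ and $S^2=-n$, and twist $X$ so that $S$ has type $(1,1)$. The twist has a line bundle of fiber degree one, hence a section. It is therefore the minimal resolution of a Weierstrass surface with rational double points. By simultaneous resolution it has arbitrarily small deformations $Y_w$ with $w\in W$. Twisting these so that $a$ has type $(1,1)$ gives small deformations of $X$, which $\omega$ tames. By the two facts above, we may thus assume that all fibers of $X$ are irreducible, and likewise for $X'$. The section then has class exactly $S$. Using $gS$ on $X'$, we can write $X=Y_w^t$ and $X'=Y_{w'}^{t'}$, so that $g$ preserves the classes of the fiber and the zero section.

The monodromy of $W$ on $\Lambda=\langle F,S\rangle^\perp$ is the full group $O^+(\Lambda)$ of isometries preserving the orientation of maximal positive subspaces. Indeed, $\Lambda$ is the unimodular Milnor lattice of the singularity $y^2=x^3+z^{6n-1}$. The subfamily $w=(\epsilon_1,z^{6n-1}+\epsilon_2z+\epsilon_3)$ contains a Morsification of it. By Ebeling's theorem \cite{E}, the monodromy group of this singularity is $O^+(\Lambda)$; compare \cite{Lo}. Hence $g$ is parallel transport along a path from $(w,t)$ to $(w',t')$ in $W\times\C^{n-1}$. By (\ref{period}), we can choose the second coordinate so that $a$ has type $(1,1)$ throughout.

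It remains to keep $a$ K\"ahler. Since $a^2>0$, $a\cdot F>0$ and the fibers are irreducible, this can fail only on a surface containing a curve $D$ with $D\cdot F>0$. There the class
\[ u=(D\cdot F)a-(a\cdot F)D\in F^\perp \]
has type $(1,1)$. It is not a multiple of $F$, by the density hypothesis. By (\ref{period}), the equations $u\cdot\Omega_j=0$ involve only $w$, and define a closed analytic subset of the universal cover of $W$. This subset is proper. Otherwise all the $O^+(\Lambda)$-translates of $u$ would have type $(1,1)$, and they span $\Lambda_\R$ modulo $F$.

There are countably many classes $D$, and each subset has real codimension at least two. So a generic path in the given homotopy class avoids them all, except perhaps at its endpoints, where $a$ is K\"ahler by assumption. The second fact above completes the proof. \qed

\section{Infinitely many nonisotopic surfaces}

We can now prove Theorem \ref{main}. Scale $\omega$ so that $a=[\omega]$ satisfies $a\cdot F=1$. Apply Proposition \ref{model} with $v=a^2$ and $p=a\cdot A$, and let $g$ be the isometry in (a). If $A\cdot F<0$, which is possible only for $n=2$, apply it to $-A$ and change the sign of $g$. In either case $gA=[\Sigma]$ and $gK=K$. By Lemma \ref{normal}, there is a class of square $2$ orthogonal to $A$ and $F$. Composing with the reflection in it if necessary, we make $g$ admissible.

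{\it The surfaces.} Both $ga$ and $a_0=[\omega_0]$ lie on the quadric
\[ \{b\ :\ b^2=a^2,\ b\cdot\Sigma=a\cdot A,\ b\cdot K=a\cdot K\}. \]
By (d), this quadric is smooth at $a_0$, and the function $b\mapsto b\cdot L$ has nonzero differential there. That function vanishes at $a_0$. By $(*)$ and Lemma \ref{dense}, we may therefore change $g$, keeping the properties above, so that $ga$ is as close to $a_0$ as we like and $s=ga\cdot L>0$. Here $L$ is oriented by $dx\wedge d\phi$.

Since $H^2(N,\R)$ is spanned by $dx\wedge d\phi$, there are closed representatives $\Omega(b)$ of the classes $b$, linear in $b$, with $\Omega(b)|_N=(b\cdot L)\,dx\wedge d\phi$. Put
\[ \omega'=\omega_0+\Omega(ga-a_0). \]
For $ga$ close to $a_0$, this form is symplectic and positive on $\Sigma$, and $s<\delta/4$. By Lemma \ref{basic} and (c), all the $\Sigma_k$ are $\omega'$-symplectic and their complements have cyclic fundamental group. By Theorem \ref{finite}, infinitely many of the pairs $(X_0,\Sigma_k)$ are mutually nondiffeomorphic.

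The twist of $X_0$ on which $ga$ has type $(1,1)$ is a small one, so $\omega'$ tames it. Hence $\omega'$ is isotopic to a K\"ahler form on this twist. By Proposition \ref{unique}, $g$ is induced by a symplectomorphism $(X,\omega)\to(X_0,\omega')$. We use it to regard the $\Sigma_k$ as $\omega$-symplectic surfaces in the class $A$. The construction of $\omega'$ applies to all classes near $ga$, so Moser's theorem also gives the stability under perturbation mentioned in the introduction.

{\it Topological isotopy.} Call a surface {\it simple} if its complement has cyclic fundamental group. Let $A$ be a nonzero class of divisibility $e$ in a closed simply connected $4$-manifold. We use two results.
\begin{itemize}
\item Two simple surfaces of the same genus in the class $A$ are topologically isotopic if $e=1$ \cite{Bo,Su}. The same holds for any $e$ if $b_2>|\mathrm{sign}|+2$ and $A$ has a locally flat simple representative of smaller genus \cite{Su}.
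\item For $h\geq1$, there is a locally flat simple representative of genus $h$ if and only if
$b_2+2h\geq\max_{0\leq i<e}|\mathrm{sign}-2i(e-i)A^2/e^2|$ \cite{LW}.
\end{itemize}
In our case $b_2=12n-2>8n+2=|\mathrm{sign}|+2$. The $\Sigma_k$ have genus $h+1$, where $2h=A^2+K\cdot A\geq A^2$. The maximum above is at most $8n+A^2/2$, so the inequality holds. Thus the $\Sigma_k$ are topologically isotopic whenever $h\geq1$ or $e=1$.

There remain tori in a class $A=eA_0$, with $A_0$ primitive and $e>1$. Construct the tori $\Sigma_k$ for $A_0$, which satisfies the same hypotheses. Let $\varphi_k$ be homeomorphisms, isotopic to the identity, with $\varphi_k(\Sigma_1)=\Sigma_k$. Surface homeomorphisms can be smoothed, and normal bundles are unique up to ambient isotopy \cite[\S9.3]{FQ}. So we may assume that $\varphi_k$ is a smooth bundle isomorphism between tubular neighborhoods.

Take a cable $\Sigma_1^*$ of degree $e$, namely the product of a circle with a connected closed $e$-braid. The cables $\varphi_k(\Sigma_1^*)$ represent $A$, are topologically isotopic, and are symplectic after shrinking. By Theorem \ref{finite}, they give infinitely many diffeomorphism types of pairs. Theorem \ref{main} is proved. \qed

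\section{Appendix}

We prove here the two statements about lattices used above. Write $H=H_2(X,\Z)=\langle F,S\rangle\oplus\Lambda$, with $S\cdot F=1$ and $S^2=-n$. The lattice $\Lambda$ is even and unimodular, of signature $(2n-2,10n-2)$. So it depends only on $n$, and contains two orthogonal hyperbolic planes.

\begin{lm}\label{normal}
Let $B,B'\in H$ be primitive modulo $F$, with $B\cdot F=B'\cdot F$ and $B^2=B'^2$. Then an isometry fixing $F$ takes $B$ to $B'$. Moreover, some class of square $2$ is orthogonal to $B$ and $F$.
\end{lm}

\noindent{\bf Proof:} Write $B=qS+mF+cv$, with $v\in\Lambda$ primitive and $\gcd(q,c)=1$. For $w\in\Lambda$, the Eichler transvection
\[ u\mapsto u+(u\cdot F)w-(u\cdot w)F-\tfrac12w^2(u\cdot F)F \]
fixes $F$ and replaces $cv$ by $cv+qw$. This vector is primitive if $v,w$ are part of a basis. Primitive vectors of $\Lambda$ with the same square are equivalent \cite{Wa}. So we may assume it is $e_1+je_2$, where $e_1,e_2$ is the standard basis of the first hyperbolic plane. The transvection with $w=e_2$ now adds $qe_2-F$ to $B$. A power of it brings $B$ to the form $qS+e_1+j'e_2$, and $j'$ is determined by $q$ and $B^2$. The second hyperbolic plane contains the required class of square $2$. \qed

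\begin{lm}\label{dense}
Let $A\in H$, and let $a\in H_\R$ have a dense group of values on the integral classes orthogonal to $A$ and $K$. Let $b\in H_\R$ lie outside the span of $A$ and $K$, with $b^2=a^2$, $b\cdot A=a\cdot A$ and $b\cdot K=a\cdot K$. Then $b$ lies in the closure of the orbit of $a$ under the admissible isometries fixing $A$.
\end{lm}

\noindent{\bf Proof:} Put $W=\{A,K\}^\perp\subset H_\R$ and $V=W\cap a^\perp$. Since $b^+=2n-1$, and $K=0$ for $n=2$, the space $V$ contains a subspace of signature $(1,2)$. Let $G$ be the identity component of the group of real isometries fixing $A$ and $K$. Let $G_a$ be the identity component of the stabilizer of $a$ in $G$. Their Lie algebras are $\bigwedge^2W$ and $\bigwedge^2V$. Both are spanned by the nilpotent elements $e\wedge w$ with $e^2=e\cdot w=0$. So both groups are generated by unipotent one-parameter subgroups. By the Borel--Harish-Chandra theorem, $\Gamma=G\cap O(H)$ is a lattice in $G$. Its elements are admissible.

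By Ratner's theorem \cite{R}, the closure of $\Gamma G_a$ is $\Gamma G'$ for a closed connected subgroup $G'\supset G_a$. The Lie algebra of $G'$ is defined over $\Q$ \cite[Prop.~3.2]{Sh}. Its annihilator is a rational space of $2$-forms on $W$ that vanish on $V$. It therefore equals $a|_W\wedge U$ for a $G_a$-invariant subspace $U\subset V^*$.

If $\dim U\geq2$, the linear forms dividing all these $2$-forms are exactly the multiples of $a|_W$. Then $a|_W$ spans a rational line, which contradicts the density hypothesis. If $\dim U=1$, a generator of $U$ is fixed by $G_a$, since $G_a$ is generated by unipotents. It then vanishes on $(\bigwedge^2V)\cdot V=V$, which is absurd. So $U=0$ and $G'=G$, and $\Gamma a$ is dense in $Ga$.

By Witt's theorem, some real isometry fixing $A$ and $K$ takes $a$ to $b$. The components of the group fixing $A$ and $K$ correspond to those of $O(W/\mathrm{rad}\,W)$. After composing with reflections in a positive and a negative vector of $V$, as needed, the isometry lies in $G$. Hence $b\in Ga$. \qed

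\begin{thebibliography}{ADK}
\bibitem[ADK]{ADK} D. Auroux, S. Donaldson, L. Katzarkov, {\it Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves}, Math. Ann. 326 (2003).
\bibitem[Bo]{Bo} S. Boyer, {\it Realization of simply-connected 4-manifolds with a given boundary}, Comment. Math. Helv. 68 (1993).
\bibitem[Bu]{Bu} N. Buchdahl, {\it On compact K\"ahler surfaces}, Ann. Inst. Fourier 49 (1999).
\bibitem[E]{E} W. Ebeling, {\it An arithmetic characterisation of the symmetric monodromy groups of singularities}, Invent. Math. 77 (1984).
\bibitem[EV]{EV} M. Entov, M. Verbitsky, {\it Unobstructed symplectic packing for tori and hyper-K\"ahler manifolds}, J. Topol. Anal. 8 (2016).
\bibitem[EP1]{EP1} T. Etg\"u, B. D. Park, {\it Non-isotopic symplectic tori in the same homology class}, arXiv:math/0212356.
\bibitem[EP2]{EP2} T. Etg\"u, B. D. Park, {\it Homologous non-isotopic symplectic tori in a K3-surface}, arXiv:math/0305201.
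\bibitem[EP3]{EP3} T. Etg\"u, B. D. Park, {\it Symplectic tori in rational elliptic surfaces}, arXiv:math/0308276.
\bibitem[FS1]{FS1} R. Fintushel, R. Stern, {\it Surfaces in 4-manifolds}, Math. Res. Lett. 4 (1997).
\bibitem[FS2]{FS2} R. Fintushel, R. Stern, {\it Symplectic surfaces in a fixed homology class}, J. Differential Geom. 52 (1999).
\bibitem[FS3]{FS3} R. Fintushel, R. Stern, {\it Tori in symplectic 4-manifolds}, Geom. Topol. Monogr. 7 (2004).
\bibitem[FQ]{FQ} M. Freedman, F. Quinn, {\it Topology of 4-manifolds}, Princeton Univ. Press, 1990.
\bibitem[FM]{FM} R. Friedman, J. Morgan, {\it Smooth four-manifolds and complex surfaces}, Springer, 1994.
\bibitem[G]{G} R. Gompf, {\it A new construction of symplectic manifolds}, Ann. of Math. 142 (1995).
\bibitem[GS]{GS} R. Gompf, A. Stipsicz, {\it 4-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.
\bibitem[H]{Hay} K. Hayden, {\it Exotically knotted disks and complex curves}, arXiv:2003.13681.
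\bibitem[IP]{IP} E. Ionel, T. Parker, {\it Gromov invariants and symplectic maps}, Math. Ann. 314 (1999).
\bibitem[La]{La} A. Lamari, {\it Le c\^one k\"ahl\'erien d'une surface}, J. Math. Pures Appl. 78 (1999).
\bibitem[LW]{LW} R. Lee, D. Wilczy\'nski, {\it Representing homology classes by locally flat surfaces of minimum genus}, Amer. J. Math. 119 (1997).
\bibitem[LN]{LN} T.-J. Li, S. Ning, {\it The spaces of K\"ahler and holomorphically tamed symplectic forms on closed 4-manifolds}, arXiv:2607.18778.
\bibitem[L\"o]{Lo} M. L\"onne, {\it Monodromy groups of regular elliptic surfaces}, arXiv:math/0006231.
\bibitem[M]{M} T. Matumoto, {\it On diffeomorphisms of a K3 surface}, in Algebraic and topological theories (Kinosaki, 1984), Kinokuniya.
\bibitem[PPV]{PPV} B. D. Park, M. Poddar, S. Vidussi, {\it Homologous non-isotopic symplectic surfaces of higher genus}, arXiv:math/0601748.
\bibitem[R]{R} M. Ratner, {\it Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).
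\bibitem[Sh]{Sh} N. Shah, {\it Uniformly distributed orbits of certain flows on homogeneous spaces}, Math. Ann. 289 (1991).
\bibitem[Sm]{Sm} I. Smith, {\it Symplectic submanifolds from surface fibrations}, Pacific J. Math. 198 (2001).
\bibitem[Su]{Su} N. Sunukjian, {\it Surfaces in 4-manifolds: concordance, isotopy, and surgery}, Int. Math. Res. Not. (2015), arXiv:1305.6542.
\bibitem[Ta]{Ta} C. H. Taubes, {\it Seiberg--Witten and Gromov invariants for symplectic 4-manifolds}, International Press, 2000.
\bibitem[To]{To} S. Tolman, {\it Non-Hamiltonian actions with isolated fixed points}, Invent. Math. 210 (2017).
\bibitem[V]{V} S. Vidussi, {\it Nonisotopic symplectic tori in the fiber class of elliptic surfaces}, arXiv:math/0402001.
\bibitem[W]{Wa} C. T. C. Wall, {\it On the orthogonal groups of unimodular quadratic forms}, Math. Ann. 147 (1962).
\end{thebibliography}
\end{document}
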